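\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=25mm]{geometry}
\newcommand{\R}{\mathbb R}\newcommand{\HH}{\mathbb H}\newcommand{\DD}{\mathbb D}
\newcommand{\p}{\partial}\newcommand{\la}{\langle}\newcommand{\ra}{\rangle}
\newcommand{\cD}{\mathcal D}\newcommand{\cF}{\mathcal F}\newcommand{\cG}{\mathcal G}
\newcommand{\cI}{\mathcal I}\newcommand{\cK}{\mathcal K}\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}\newcommand{\cO}{\mathcal O}\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}\newcommand{\cU}{\mathcal U}\newcommand{\cV}{\mathcal V}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\sB}{\mathsf B}\newcommand{\sH}{\mathsf H}\newcommand{\sL}{\mathsf L}
\newcommand{\sM}{\mathsf M}\newcommand{\sN}{\mathsf N}\newcommand{\sR}{\mathsf R}
\newcommand{\sT}{\mathsf T}\newcommand{\be}{\mathbf e}
\newcommand{\vs}{\varsigma}\newcommand{\vt}{\vartheta}\newcommand{\lam}{\lambda}
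\newcommand{\lL}{\lesssim_L}\newcommand{\av}[1]{[\![#1]\!]}
\newcommand{\sgn}{\operatorname{sgn}}\newcommand{\Res}{\mathrm{Res}}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{remark}\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}
\title{The lifetime of leapfrogging for viscous vortex rings}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
We consider axisymmetric Navier--Stokes flows without swirl that start from several coaxial circular filaments. For every $s<1$ and large Reynolds number $\mathrm{Re}$, we prove that the rings keep Gaussian cores and obey Dyson's equations, with Kelvin--Saffman self-induction, up to time $T_{\rm adv}\mathrm{Re}^s$, as long as they stay apart and their radii stay in a compact range. We then determine how long two identical rings leapfrog. Viscosity widens their relative orbit according to an explicit law, and the rings separate while their cores are still thin. The total number of passages on these time scales is $\mathrm{Re}^{s_*+o(1)}$, where $s_*\in(0,1)$ is an explicit function of the initial distance. The stability proof rests on a positive commutator estimate at the Lamb--Oseen vortex.
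\end{abstract}
\maketitle

\section{Introduction}

Two vortex rings on a common axis can pass through each other many times. The front ring widens and slows down, the rear ring shrinks and overtakes it, and the roles are exchanged. Helmholtz \cite{H} described this \emph{leapfrogging} in 1858. In a viscous fluid it cannot last forever. We ask how many passages occur at large Reynolds number, and what ends them.

The azimuthal vorticity $\omega$ of an axisymmetric flow without swirl solves
\begin{equation}\label{NS}
\p_t\omega+\p_r\psi\,\p_z\frac\omega r-\p_z\psi\,\p_r\frac\omega r
=\nu\Big(\p_r^2\omega+\p_z^2\omega+\p_r\frac\omega r\Big),\qquad
\psi=\int_\HH\cG(\cdot,X')\omega(X')\,dX',
\end{equation}
for $X=(r,z)\in\HH=(0,\infty)\times\R$, with $\omega=0$ on the axis. Here
\begin{equation}\label{Green}
\cG(X,X')=\frac{\sqrt{rr'}}{2\pi}F\Big(\frac{|X-X'|^2}{rr'}\Big),\qquad
F(a)=\int_0^\pi\frac{\sin^2\phi\,d\phi}{(2-2\cos\phi+a)^{3/2}} .
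\end{equation}
The initial vorticity is
\begin{equation}\label{data}
\omega(0)=\sum_{i=1}^N\Gamma_i\delta_{X_i^0},\qquad \Gamma_i\ne0,\quad X_i^0=(r_i^0,z_i^0)\in\HH\ \text{distinct}.
\end{equation}
These data are fixed as $\nu\to0$. The advection time $T_{\rm adv}$ is thus of order one, while the Reynolds number and the diffusion time are of order $\nu^{-1}$. Throughout,
\[
\mu=\sqrt{\nu t},\qquad L=\log(1/\mu),\qquad\lam=\log(1/\nu).
\]

\subsection{Classical models and inviscid leapfrogging}
Dyson \cite{Dy} derived a system of ordinary differential equations for thin coaxial rings; its orbits are classified in \cite{BKM}. With the viscous cores of Tung and Ting \cite{TT} and Saffman \cite{Sa}, the system for the centers $X_i=(r_i,z_i)$ is
\begin{equation}\label{Dyson}
\begin{aligned}
\dot r_i&=-\frac1{r_i}\sum_{j\ne i}\Gamma_j\p_{z_i}\cG(X_i,X_j),\\
\dot z_i&=\frac{\Gamma_i}{4\pi r_i}\Big(\log\frac{r_i}{\delta_i}+\frac32\log2+\frac{\gamma_E-1}2\Big)+\frac1{r_i}\sum_{j\ne i}\Gamma_j\p_{r_i}\cG(X_i,X_j).
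\end{aligned}
\end{equation}
Here $\gamma_E$ is Euler's constant. The core width $\delta_i$ remembers the past stretching of the ring:
\begin{equation}\label{width}
\delta_i^2=\nu t\,\frac{b_i}{r_i},\qquad b_i(t)=\frac1t\int_0^tr_i(t')\,dt'.
\end{equation}

For the Euler equations, D\'avila, del Pino, Musso and Wei \cite{DDMW} constructed smooth solutions that leapfrog for a finite time. Other regimes and more general data are treated in \cite{BCM2,DHLM}. Garc\'ia, Hassainia and Hmidi \cite{GHH} obtained time-periodic leapfrogging rings. For the Navier--Stokes equations, the computations of Riley and Stevens \cite{RS} show a number of passages that grows with the Reynolds number, followed by a merger.

\subsection{Singular initial data and long-time dynamics}
By a \emph{solution} we mean a mild solution in $C((0,\infty);L^1\cap L^\infty(\HH))$ that is bounded in $L^1$ and converges weakly to \eqref{data} as $t\to0$. For one filament, existence is due to Feng and \v Sver\'ak \cite{FS} and uniqueness to Gallay and \v Sver\'ak \cite{GS19}. L\'evy and Liu \cite{LL} proved that the solution is unique whenever all $\Gamma_i$ are positive.

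Gallay and \v Sver\'ak \cite{GS24} justified \eqref{Dyson} for $N=1$ and $t\le\nu^{-s}$ with $s$ small. P.~Zhang and Y.~Zhang \cite{ZZ} reached every $s<1$, and their paper is our starting point. For several viscous rings, Butt\`a, Cavallaro and Marchioro \cite{BCM1} treated a regime in which the interaction vanishes in the limit. In the plane, Gallay \cite{Ga} treated general point vortices on bounded time intervals. Longer intervals are reached for special configurations in \cite{DG,ZZ2,DD,DT}.

\subsection{Main results}
The first theorem requires neither a sign condition nor a relative equilibrium.

\begin{Theorem}\label{T1}
Fix the data \eqref{data}, $s\in(0,1)$, and $A>1$ with $A^{-1}<r_i^0<A$. There are $\nu_0,C>0$ with the following property. For $\nu\le\nu_0$ there exist a solution $\omega$, a time $T\in(0,\nu^{-s}]$, and absolutely continuous curves $X_i$ with $X_i(0)=X_i^0$, such that
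\begin{equation}\label{L1}
\int_\HH\Big|\omega(t,X)-\sum_{i=1}^N\frac{\Gamma_i}{4\pi\delta_i^2}\exp\Big(-\frac{|X-X_i(t)|^2}{4\delta_i^2}\Big)\Big|\,dX\le C\mu L^C,\qquad0<t\le T .
\end{equation}
The curves solve \eqref{Dyson} almost everywhere, up to errors bounded by $C(\mu+\nu)L^C$, and satisfy
\begin{equation}\label{sep}
A^{-1}\le r_i\le A,\qquad|X_i-X_j|\ge\lam^{-A}\quad(i\ne j).
\end{equation}
Either $T=\nu^{-s}$, or one of the inequalities \eqref{sep} is an equality at time $T$.
\end{Theorem}

Now take two identical rings at distance $d>0$. After scaling,
\begin{equation}\label{pair}
\omega(0)=\delta_{(1,d)}+\delta_{(1,0)},
\end{equation}
and the solution is unique. Put $\zeta=z_1-z_2$. A \emph{passage} is a zero of $\zeta$, and $\cN(t)$ is the number of passages in $[0,t]$. Define
\[
U(\zeta)=\frac{F(\zeta^2)}{2\pi},\qquad
J(D)=\int_{-D}^D\sqrt{U(\zeta)-U(D)}\,d\zeta,\qquad
\Pi(D)=\int_{-D}^D\frac{d\zeta}{\sqrt{U(\zeta)-U(D)}} .
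\]
We have $U'<0$ on $(0,\infty)$ and $U(\zeta)\sim\frac14|\zeta|^{-3}$ at infinity. Hence $J$ increases from $0$ to a finite limit $J(\infty)$, and
\[
s_*=1-\frac{J(d)^2}{J(\infty)^2}\in(0,1).
\]

\begin{Theorem}\label{T2}
Fix $d>0$ and $s\in(0,1)$. For the data \eqref{pair} and small $\nu$, Theorem \ref{T1} holds with $A=2$ and $T=\nu^{-s}$. At each passage the smaller ring overtakes the larger one. As $\nu\to0$, the following hold.
\begin{enumerate}
\item[(i)] If $s<s_*$, define $D$ by $J(D)=J(d)/\sqrt{1-s}$. Then
\[
\max_{t\le\nu^{-s}}|\zeta(t)|\to D,\qquad
\cN(\nu^{-s})\sim\frac1{\Pi(D)}\sqrt{\frac{(1-s)\log(1/\nu)}{2\pi}}\;\nu^{-s}.
\]
\item[(ii)] If $s\ge s_*$, then for every fixed $R>0$,
\[
\cN(\nu^{-s})=\nu^{-s_*+o(1)},\qquad
\big|\{t\le\nu^{-s}:|\zeta(t)|\le R\}\big|=\nu^{-s_*+o(1)} .
\]
\end{enumerate}
\end{Theorem}

\begin{Remark}
Thus the leapfrogging ends by separation, long before the cores could merge. The exponent $s_*$ decreases from $1$ to $0$ as $d$ runs over $(0,\infty)$, so the whole range $s<1$ of Theorem \ref{T1} is needed. Heuristically, \eqref{Dyson} and \eqref{width} give $\ddot\zeta\approx\frac L{2\pi}U'(\zeta)$. The potential well becomes shallower as $L$ decreases, while the action $\sqrt L\,J(D)$ is preserved. At $t=\nu^{-s_*}$ the well no longer contains an orbit with that action.
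\end{Remark}

\begin{Remark}
Theorem \ref{T2} is asymptotic in $\log(1/\nu)$, so it does not conflict with the mergers computed at moderate Reynolds numbers. We claim nothing about times of order $\nu^{-1}$ or about non-axisymmetric perturbations.
\end{Remark}

\subsection{Proof strategy and new ingredients}
We take from \cite{Ga,GS24,DG,ZZ} the plan of building a high-order approximation and estimating the error in a Gaussian weighted space. The Arnold energy of \cite{GS24,ZZ} is suited to a core that is nearly steady in a moving frame. Interacting rings change shape on the advection scale. The time derivative of that energy then contains a rate of order $\mu$, which exceeds the viscous rate $1/t$ once $t\gg\nu^{-1/3}$.

\smallskip\noindent\textbf{Step 1. Cores as rearrangements.}
In Section \ref{S3}, each core is a radial profile composed with an area-preserving map, as in classical averaging theory. In the new coordinates the streamlines are circles up to $O(\nu\mu)$, and the radial profile changes only through viscosity.

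\smallskip\noindent\textbf{Step 2. Inviscid damping in the energy.}
An explicit virial inequality (Lemma \ref{virial}) gives a bounded multiplier that damps a weak norm of the non-radial error at the rotation rate $\mu^{-2}$. This is a positive commutator argument in the sense of Mourre \cite{Mo}, with a bounded function of the dilation generator as in \cite{So}. Such arguments were applied to shear flows in \cite{GNRS}; linear damping for vortices was proved by other means in \cite{BCV}. The radial error is not damped in this way. In Section \ref{S4} we decouple it by a superadiabatic expansion, in the spirit of \cite{Ne}.

\smallskip\noindent\textbf{Step 3. The binding energy.}
Section \ref{S6} gives a balance law for the binding energy of the pair, with errors that decay as the rings separate. In Section \ref{S7}, averaging yields (i), and a virial identity for the relative motion yields (ii).

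\subsection{Notation}
On $\R^2$ we use polar coordinates $(\rho,\theta)$, the discs $\DD_R=\{\rho\le R\}$, and the bracket $\{f,g\}=\p_1f\p_2g-\p_2f\p_1g=\nabla^\perp f\cdot\nabla g$. The $L^2$ norm and product are $\|\cdot\|$ and $\la\cdot,\cdot\ra$. The angular average is $\cP_0$, and \emph{non-radial} means $\cP_0f=0$. Set $\cK=(-\Delta)^{-1}$ and
\[
x=\frac{|\xi|^2}4,\quad G=\frac{e^{-x}}{4\pi},\quad g_0=e^{-x/2},\quad\sigma=\frac{1-e^{-x}}x,\quad\cL=\Delta+\frac12\xi\cdot\nabla+1 .
\]
Let $\cO_n$ be the Fr\'echet space of smooth functions all of whose derivatives are $O(\la\xi\ra^n)$. Put $\cO=\bigcup_n\cO_n$ and $\cZ=G\cO$. A set is bounded in $\cO$ if it is bounded in some $\cO_n$. We also use $\cV=H^1\cap\la\xi\ra^{-1}L^2$ and $\cU_k=\la\xi\ra^{-k}H^1$. A subscript $\perp$ denotes the non-radial functions orthogonal to $\xi_1g_0$ and $\xi_2g_0$.

Constants depend only on the data, $s$ and $A$, and $\nu$ is always small. We write $a\lL b$ for $a\le CL^Cb$. A quantity is \emph{negligible} if it is $O(e^{-cL^2})$. Since $\mu\le\nu^{(1-s)/2}$, it is then smaller than every power of $\mu\nu$. Fix a smooth nonincreasing $\vt_0$, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. Put $\vt=\vt_0(\rho/L)$ and $\tilde\vt=\vt_0(\rho/L-2)$.

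\section{Vorticity formulation and basic operators}\label{S2}

\subsection{Moving coordinates}
Put $Y=(y,z)=(r^2/2,z)$ and $q=\omega/r$. Then $q\,dY=\omega\,dX$, and with brackets taken in $Y$,
\begin{equation}\label{qeq}
\p_tq+\{\psi,q\}=\nu\mathcal Aq,\qquad\mathcal Aq=\p_y^2(2yq)+\p_z^2q,\qquad\mathcal A^*\psi=-r^2q .
\end{equation}
The operator $\mathcal A$ is the Laplacian of $\R^4\times\R$ acting on functions of $(r,z)$. For given $\psi$, the first equation obeys the comparison principle and does not increase the mass of nonnegative solutions.

Let $X_i(t)$ be a curve, and let $t\dot b_i=r_i-b_i$. Set
\[
\vs_i=b_i/r_i,\quad\delta_i=\mu\sqrt{\vs_i},\quad\varepsilon_i=\delta_i/r_i,\quad
\mathsf Y_i(\xi)=(r_i^2/2,z_i)+\delta_i(r_i\xi_1,\xi_2).
\]
The Jacobian of $\mathsf Y_i$ is $\mu^2b_i$, whose time derivative is $\nu r_i$. Given $\chi_i(t,\xi)$, let $\Phi_i^u$ be the flow of $\nabla^\perp\chi_i$ at frozen $t$. Put $\Phi_i=\Phi_i^1$ and $\Xi_i=\mathsf Y_i\circ\Phi_i$. The \emph{profile} of a function $q_i$ is $W=\Gamma_i^{-1}\mu^2b_i\,q_i\circ\Xi_i$. If $q_i$ solves the first equation in \eqref{qeq}, the chain rule gives
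\begin{equation}\label{Weq}
\delta_i^2\p_tW+\{\Psi,W\}=\nu\cL_iW,
\end{equation}
where $\cL_i(w\circ\Phi_i)=(\cL w+2\varepsilon_i\p_1^2(\xi_1w))\circ\Phi_i$ and
\begin{equation}\label{Psi}
\Psi=h\circ\Phi_i-\delta_i^2\int_0^1(\p_t\chi_i)\circ\Phi_i^u\,du,\qquad
h=\frac{\psi\circ\mathsf Y_i}{r_i}-\delta_i(\dot z_i\xi_1-\dot r_i\xi_2)+\frac{\delta_i^2\dot r_i}{2r_i}\xi_1\xi_2 .
\end{equation}
Since $\Phi_i$ preserves area, $\cL_i$ is in divergence form.

\subsection{Expansion of the Biot--Savart law}
Near $a=0$ one has $F(a)=F_1(a)\log(8/\sqrt a)+F_2(a)$, with $F_1,F_2$ analytic, $F_1(0)=1$ and $F_2(0)=-2$; see \cite{GS24}. With $n=(\xi-\xi')/|\xi-\xi'|$, it follows that
\begin{equation}\label{kernel}
r_i^{-1}\cG(\mathsf Y_i(\xi),\mathsf Y_i(\xi'))=\mathsf a\log\frac8{\varepsilon_i|\xi-\xi'|}+\mathsf b .
\end{equation}
Here $\mathsf a$ is a smooth function of $(\varepsilon_i\xi,\varepsilon_i\xi')$ near the origin, and $\mathsf b$ is a smooth function of these variables and of $n$. To first order in $\varepsilon_i$,
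\begin{equation}\label{first}
2\pi\mathsf a=1+\tfrac{\varepsilon_i}2(\xi_1+\xi_1')+\cdots,\qquad
2\pi\mathsf b=-2+\tfrac{\varepsilon_i}2(\xi_1+\xi_1')(n_1^2-1)+\cdots .
\end{equation}
The difference $\Phi_i(\xi)-\Phi_i(\xi')$ is a smooth matrix applied to $\xi-\xi'$. So the kernel has the same form, with coefficients smooth in $(\xi,\xi',n)$, when $\mathsf Y_i$ is replaced by $\Xi_i$.

\begin{Lemma}\label{order}
Let $\mathsf a(\xi,\xi')$ and $\mathsf b(\xi,\xi',n)$ be smooth and supported in $\xi,\xi'\in\DD_R$, $R\ge1$. The operator with kernel $\mathsf a\log|\xi-\xi'|+\mathsf b$ maps $H^{-1}$ to $H^1$, with norm at most $CR^C\|(\mathsf a,\mathsf b)\|_{C^k}$ for a universal $k$.
\end{Lemma}
\begin{proof}
Expand the coefficients in Fourier series in $\xi$, $\xi'$ and $n$. This reduces the claim to convolution with smooth truncations of $\log\rho$ and $e^{im\theta}$. Their Fourier transforms at frequency $\omega'$ are $O(R^C\la m\ra^C\la\omega'\ra^{-2})$.
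\end{proof}

\subsection{Properties of $\Lambda$ and $\cL$}
Let $\Lambda\eta=\{\cK G,\eta\}+\{\cK\eta,G\}$. In the variable $f=\eta/g_0$, the operators $\cL$ and $\Lambda$ become $\sL$ and $-\frac1{8\pi}\p_\theta\sH$, where
\[
\sL=\Delta-\frac{|\xi|^2}{16}+\frac12,\qquad\sH=\sigma-g_0\cK g_0 .
\]
Both are self-adjoint and commute with rotations. Moreover $\sL(\xi g_0)=-\frac12\xi g_0$, and
\begin{equation}\label{gap}
-\la\sL f,f\ra\ge c\|f\|_\cV^2-C\la f,g_0\ra^2 .
\end{equation}
By Mehler's formula, $e^{\tau\cL}$ is bounded on each $G\cO_n$, uniformly in $\tau\ge0$. The kernel of $\sH$ on non-radial $L^2$ functions is spanned by $\xi_1g_0$ and $\xi_2g_0$; see \cite{Ma}.

\begin{Lemma}\label{inverse}
For $k\ge0$, $\sH:\cU_{k,\perp}\to\cU_{k+2,\perp}$ is an isomorphism. The operator $\Lambda$ has a bounded inverse on the non-radial elements of $\cZ$ with zero first moments.
\end{Lemma}
\begin{proof}
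From $\cU_k$ to $\cU_{k+2}$, multiplication by $\sigma$ is invertible and $g_0\cK g_0$ is compact. The Fredholm alternative gives the first claim. If $\eta_1\in\cZ$, the resulting solution of $\Lambda\eta=\eta_1$ satisfies $\sigma\eta=e^{-x}\cK\eta-8\pi\p_\theta^{-1}\eta_1$. By induction all derivatives of $\eta$ decay rapidly. Hence $\cK\eta\in\cO_0$ and $\eta\in\cZ$, with bounds.
\end{proof}

\begin{Proposition}[Positive commutator]\label{Mourre}
There are a norm $\|\cdot\|_*$ on non-radial $L^2$ functions and a real self-adjoint operator $\sM$ with $\sM\cP_0=0$, bounded in the norms of $L^2$, $\cV$ and $\|\cdot\|_*$, such that
\begin{equation}\label{M1}
\la\p_\theta\sH f,\sM f\ra\ge c\|f\|_*^2,\qquad f\in\cV_\perp .
\end{equation}
For non-radial $f\in\cV$ and smooth radial $a$ supported in $\DD_R$, $R\ge1$, one also has
\begin{equation}\label{M2}
|\la a\p_\theta f,\sM f\ra|\le CR^C\|a\|_{C^4}\|f\|_*^2,\qquad
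|\la f,\varphi\ra|+|\la\p_\theta f,\varphi\ra|\le C\|f\|_*\|\la\xi\ra^2\nabla\varphi\| .
\end{equation}
\end{Proposition}
\begin{proof}See Appendix \ref{App}.\end{proof}

\section{Construction of approximate solutions}\label{S3}

Fix $M$ so large that $(\mu+\nu)^M\le\nu^{20}$ whenever $\mu\le\nu^{(1-s)/2}$ and $\nu$ is small. Indices $\alpha=(k,l)$ range over $k\ge1$, $l\ge0$, $|\alpha|=k+l\le M$. The approximation is a function of parameters $\mathfrak p=(\mu,X,b,(Q_{i,\alpha}))$, where the $Q_{i,\alpha}\in\cZ$ are radial with zero mass. We call $\mathfrak p$ \emph{admissible} if \eqref{sep} holds, $A^{-1}\le b_i\le A$, $\mu\le\nu^{(1-s)/2}$, and the $L^{-C}Q_{i,\alpha}$ lie in a fixed bounded set.

A function of $(\mathfrak p,\xi)$ is $O^L(\kappa)$ if it is $\lL\kappa$ for admissible $\mathfrak p$ and $\xi\in\DD_{4L}$, together with each of its derivatives in $\xi$, $\log\mu$, $X$, $b$ and $Q_{i,\alpha}$. We use the same notation for operators.

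A \emph{coefficient} is a finite sum of products $cP$. Here $c$ is a polynomial in $L$, $r_i^{\pm1/2}$, $b_i^{\pm1/2}$, $\log r_i$, $\log b_i$ and the derivatives (of order $\ge0$) of $\cG$ at $(X_i,X_j)$, $i\ne j$. The factor $P$ is a bounded multilinear expression in the $Q_{j,\alpha}$, possibly constant, with values in $\R^2$, $\cO$ or $\cZ$. Every coefficient is $O^L(1)$.

\subsection{The expansion}
Given coefficients $\chi_{i,\alpha}$, $V_{i,\alpha}$, $S_{i,\alpha}$, put
\[
Q_i=G+\sum_\alpha\mu^k\nu^lQ_{i,\alpha},\qquad\chi_i=\sum_\alpha\mu^k\nu^l\chi_{i,\alpha},\qquad
V_i=(V_i^r,V_i^z)=\sum_\alpha\mu^{k-1}\nu^lV_{i,\alpha}.
\]
The model dynamics is $\dot X=V$, together with
\begin{equation}\label{slow}
t\dot b_i=r_i-b_i,\qquad t\p_tQ_{i,\alpha}=\Theta_{i,\alpha}:=\vs_i^{-1}(\cL Q_{i,\alpha}+S_{i,\alpha})-\tfrac k2Q_{i,\alpha}.
\end{equation}
Along it, $\mu^2\p_t$ acts on functions of $\mathfrak p$ as the derivation
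\[
\cD=\nu\cD_1+\mu^2V\cdot\p_X,\qquad
\cD_1=\tfrac12\mu\p_\mu+\sum_i(r_i-b_i)\p_{b_i}+\sum_{i,\alpha}\Theta_{i,\alpha}\p_{Q_{i,\alpha}} .
\]
It maps $O^L(\kappa)$ to $O^L((\nu+\mu^2)\kappa)$. Let $q_i^a$ be the function with profile $\vt Q_i$, and let $\psi^a$ be the stream function of $q^a=\sum q_i^a$. Define $\Psi_i$ by \eqref{Psi}, with $\psi$, $\dot X$, $\mu^2\p_t$ replaced by $\psi^a$, $V$, $\cD$. The residual is
\[
\Res_i=\vs_i\cD Q_i+\{\Psi_i,Q_i\}-\nu\cL_iQ_i .
\]

\begin{Proposition}\label{approx}
There are coefficients $\chi_{i,\alpha}\in\cO$, $V_{i,\alpha}\in\R^2$, $S_{i,\alpha}\in\cZ$, involving only those $Q_{j,\alpha'}$ with $|\alpha'|<|\alpha|$, such that $S_{i,\alpha}$ is radial with zero mass and
\begin{equation}\label{res}
G^{-1}\Res_i=O^L(\nu^{20}\mu),\qquad\int\Phi_i\,\vt Q_i\,d\xi=O^L(\nu^{20}\mu).
\end{equation}
\end{Proposition}
\begin{proof}
\textbf{Step 1. Reduction to formal series.} Freeze $L$ and regard the two left-hand sides as functions of $(\mu,\nu)$. By \eqref{kernel} they are smooth up to $\mu=0$, and each derivative is $O^L(1)$. Indeed, after taking $\xi'-\xi$ as integration variable, derivatives fall only on smooth factors. Both functions vanish at $\mu=0$.

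If $\vt$ is replaced by $1$ in their Taylor coefficients, these change by negligible amounts and become coefficients in the sense above. Those of $\Res_i$ are $\cZ$-valued. By Taylor's formula it suffices to cancel these formal coefficients in total degree at most $M$. We argue by induction on $|\alpha|$.

\textbf{Step 2. The non-radial part.} This part of $\Res_i$ is $\{\Psi_i,Q_i\}-\nu(1-\cP_0)\cL_iQ_i$. The unknowns of index $\alpha$ enter $Q_i\circ\Phi_i^{-1}$ at order $\mu^k\nu^l$ as $Q_{i,\alpha}-\{\chi_{i,\alpha},G\}$. We have $\Lambda Q_{i,\alpha}=0$, the operator $\cD$ raises the total degree, and the gradient of the field of any other ring carries a factor $\mu$. So the coefficient of $\mu^k\nu^l$ is
\[
-\Gamma_i\Lambda\big(\tfrac12G\,\p_\theta\chi_{i,\alpha}\big)-\sqrt{\vs_i}\,V_{i,\alpha}\cdot\nabla G+P_{i,\alpha},
\]
where $P_{i,\alpha}\in\cZ$ is non-radial and is determined by lower degrees. Choose $V_{i,\alpha}$ to cancel the first moments of $P_{i,\alpha}$. Lemma \ref{inverse} then gives a non-radial $\chi_{i,\alpha}$ that cancels the whole expression.

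Since $\Lambda\nabla G=0$, we may add a linear function to $\chi_{i,\alpha}$. The coefficient of $\mu^k\nu^l$ in $\int\Phi_iQ_i$ is $\int G\nabla^\perp\chi_{i,\alpha}$ plus known terms, and exactly one choice makes it zero.

\textbf{Step 3. The radial part.} This part is $\nu(\vs_i\cD_1Q_i-\cP_0\cL_iQ_i)$. Define $S_{i,\alpha}$ by writing the coefficient of $\mu^k\nu^l$ in $\cP_0\cL_iQ_i$ as $\cL Q_{i,\alpha}+S_{i,\alpha}$. It involves only $Q$'s of lower degree, and it has zero mass because $\cL_i$ is in divergence form. The definition of $\Theta_{i,\alpha}$ cancels the corresponding term.
\end{proof}

Let $X(t)$ be any continuous curve satisfying \eqref{sep}. The triangular system \eqref{slow}, with $b_i(t_0)=r_i(t_0)$ and $Q_{i,\alpha}(t_0)=0$, is solved by
\begin{equation}\label{Duh}
Q_{i,\alpha}(t)=\int_{t_0}^t\Big(\frac{t'}t\Big)^{k/2}\exp\Big(\cL\int_{t'}^t\frac{dt''}{\vs_it''}\Big)\frac{S_{i,\alpha}}{\vs_i}(t')\,\frac{dt'}{t'} .
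\end{equation}
Since $k\ge1$, induction shows that $\mathfrak p(t)$ is admissible, uniformly in $t_0\ge0$.

\begin{Remark}\label{inter}
Call a term an \emph{interaction term} if it contains $\cG(X_i,X_j)$ or one of its derivatives. All operations in the proof send interaction terms to interaction terms. Deleting them therefore gives the construction for a single ring.
\end{Remark}

\subsection{Circular streamlines and balance laws}
Let $\bar\Psi_i=\cP_0\Psi_i$ and $E[q]=\frac12\int\psi q\,dY$.

\begin{Proposition}\label{laws}
One has
\begin{gather}
\Psi_i-\bar\Psi_i=O^L(\nu\mu),\qquad\nabla(\bar\Psi_i-\Gamma_i\cK G)=O^L(\mu),\label{circ}\\
\Gamma_i(r_iV_i^r,V_i^z)=\int q_i^a\,\nabla^\perp_Y\psi^a\,dY+O^L(\nu^{20}),\label{speed}\\
\mu^{-2}\cD E[q^a]=-\nu\int r^2(q^a)^2\,dY+O^L(\nu^{20}/\mu).\label{energy}
\end{gather}
Moreover, $V$ equals the right-hand side of \eqref{Dyson} up to $O^L(\mu+\nu^{20})$.
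\end{Proposition}
\begin{proof}
We have $\{\Psi_i,Q_i\}=\frac12G(1+O^L(\mu))\p_\theta\Psi_i$ and $\cL_iQ_i=G\,O^L(\mu)$. The non-radial part of \eqref{res} thus gives the first bound in \eqref{circ}. The second follows from \eqref{kernel}.

By \eqref{res}, the function $\mu^{-2}\cD q_i^a+\{\psi^a,q_i^a\}-\nu\mathcal Aq_i^a$ has profile $G\,O^L(\nu^{20}/\mu)$, supported in $\DD_{2L}$, up to negligible terms. Test it with $Y-\mathsf Y_i(0)$, which $\mathcal A^*$ annihilates, and use the second bound in \eqref{res}. This gives \eqref{speed}. Testing with $\psi^a$ and summing over $i$ gives \eqref{energy}.

In \eqref{speed}, the other rings produce the sums in \eqref{Dyson} up to $O^L(\mu)$. The self-induced radial velocity is exactly zero, since $\p_z\cG$ is antisymmetric. For the axial one, symmetry of the kernel lets us replace $\p_{\xi_1}$ by $\frac12(\p_{\xi_1}+\p_{\xi_1'})$. Then \eqref{first} gives
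\[
\frac{\Gamma_i}{4\pi r_i}\iint\Big(\log\frac8{\varepsilon_i|\xi-\xi'|}+n_1^2-1\Big)G(\xi)G(\xi')\,d\xi\,d\xi'+O^L(\mu).
\]
The Gaussian means of $\log|\xi-\xi'|$ and $n_1^2$ are $\frac12(\log8-\gamma_E)$ and $\frac12$. This yields the constant in \eqref{Dyson}.
\end{proof}

\section{Estimation of the error}\label{S4}

We start at a time $t_0\in(0,\nu)$, with $X_i=X_i^0$, $b_i=r_i^0$ and $Q_{i,\alpha}=0$. Let $q_i(t_0)$ have profile $\tilde\vt G$. Let $q$ be the global smooth solution of \eqref{qeq} with $q(t_0)=\sum q_i(t_0)$; see \cite{GS15}. Write $q=\sum q_i$, where each $q_i$ solves the linear equation with the full stream function $\psi$. Then $q_i/\Gamma_i$ is nonnegative and has mass at most $1$.

Given a curve $X(t)$, define $\mathfrak p(t)$ by \eqref{slow}, let $W_i$ be the profile of $q_i$, and put
\[
\eta_i=\vt(W_i-Q_i),\qquad f_i=\eta_i/g_0,\qquad f=(f_1,\dots,f_N),\qquad\be=\dot X-V .
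\]

\begin{Proposition}\label{stab}
There is a $C^1$ curve $X$, defined until $\nu^{-s}$ or until equality occurs in \eqref{sep}, such that, uniformly in $t_0$,
\begin{equation}\label{final}
\|f\|\lL\nu^{19}\mu,\qquad|\be|\lL\nu^{19},\qquad\int\vt W_i\,d\xi\ge1-e^{-L^2/8}.
\end{equation}
\end{Proposition}

The proof is a continuity argument. Let $\bar q_i=(\mu^2b_i)^{-1}e^{\mu^{1/6}}(\tilde\vt G)\circ\Xi_i^{-1}+e^{-2L^2}$, and assume
\begin{equation}\label{boot}
\|f\|\le\nu^4\mu^{1/2},\qquad q_i/\Gamma_i\le2\bar q_i,\qquad\int\vt W_i\,d\xi\ge1-e^{-L^2/8}.
\end{equation}
These bounds are strict at $t_0$, where $f=0$. They imply $|W_i|\le CG$ on $\DD_{2L}$. They also imply that $\la f_i,g_0\ra$ is negligible, and that $q^{\rm out}=\sum(1-\vt\circ\Xi_i^{-1})q_i$ is negligible in $L^1\cap L^\infty$. The velocity kernel is $O(|X-X'|^{-1})$ by \cite[Section 2]{GS15}, so the velocity induced by $q^{\rm out}$ is negligible on the cores.

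\subsection{Equation for the error}
The profile $W_i$ solves \eqref{Weq} on $\DD_{4L}$ with stream function
\[
\Psi_i^\star=\Psi_i+\varphi_i+\varphi_i^{\rm out}-\mu\be\cdot k_i,\qquad
\varphi_i(\xi)=\sum_j\frac{\Gamma_j}{r_i}\int\cG(\Xi_i(\xi),\Xi_j(\xi'))\eta_j(\xi')\,d\xi' .
\]
Here $\varphi_i^{\rm out}$ comes from $q^{\rm out}$. By \eqref{Psi}, $\be\cdot k_i=\sqrt{\vs_i}(\be_i^z\xi_1-\be_i^r\xi_2)+O^L(\mu)\be$. Since $\eta$ is bounded, $|\nabla\varphi_i|\lL\|\eta\|_{L^4}\le C\|f\|^{1/2}$. With \eqref{circ}, this gives
\begin{equation}\label{eps}
\epsilon:=\nu^{-1}\max_i\|\nabla(\Psi_i^\star-\bar\Psi_i)\|_{L^\infty(\DD_{4L})}\lL\mu+\nu^{-1}\big(\|f\|^{1/2}+|\mu\be|\big).
\end{equation}
Subtract the equation for $Q_i$ and multiply by $\vt$:
\begin{align*}
\delta_i^2\p_t\eta_i+\{\bar\Psi_i,\eta_i\}+\vt\{\varphi_i-\mu\be\cdot k_i,Q_i\}
={}&\nu\cL_i\eta_i-\{\Psi_i^\star-\bar\Psi_i,\eta_i\}-\vt\Res_i-\vt\{\varphi_i^{\rm out},Q_i\}\\
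&+\big(\delta_i^2\p_t\vt+\{\Psi_i^\star-\bar\Psi_i,\vt\}-\nu[\cL_i,\vt]\big)(W_i-Q_i).
\end{align*}
The last line is supported where $\rho\ge L$. After division by $g_0$, its $\cV^*$ norm is $(1+\epsilon)$ times a negligible quantity. The function $(1-\vt)\{\cK\eta_i,G\}/g_0$ is negligible too.

For radial $Q$ we have $\{\varphi,Q\}=-\p_\theta(\varphi\,\p_\rho Q/\rho)$. With $\gamma_i=-\Gamma_i/(8\pi\vs_i)$, the system therefore takes the form
\begin{equation}\label{feq}
\mu^2\p_tf+\p_\theta\big(\gamma\sH f+af+\sR_0f-\mathsf Z\mu\be\big)=\nu(\vs^{-1}\sL f+\cF),
\end{equation}
where $\gamma$, $a$ and $\vs$ act diagonally, and
\[
a_i=\frac{\tilde\vt\,\p_\rho(\bar\Psi_i-\Gamma_i\cK G)}{\vs_i\rho}=O^L(\mu),\qquad
(\mathsf Z\be)_i=-\frac{\vt\,\p_\rho Q_i}{\vs_ig_0\rho}\,\be\cdot k_i .
\]
The term $(\sR_0f)_i$ is $-\vt(\varphi_i\p_\rho Q_i-\Gamma_i\cK\eta_i\,\p_\rho G)/(\vs_ig_0\rho)$. In it we subtract from each kernel in $\varphi_i$ its constant leading term, which does not affect \eqref{feq}, and we insert $\tilde\vt$ in front of $f$. Then \eqref{kernel} and Lemma \ref{order} show that $\sR_0=O^L(\mu)$ from $H^{-1}$ to $H^1$, with kernel supported in $\DD_{4L}\times\DD_{4L}$.

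Since $\cL_i-\cL$ is a second-order operator with coefficients $O^L(\mu)$, we have
\begin{equation}\label{F}
\|\cF\|_{\cV^*}\lL(\mu+\epsilon)\|f\|_\cV+(1+\epsilon)\nu^{19}\mu .
\end{equation}
After integration by parts, $\la\cF,\xi g_0\ra$ obeys the same bound with $\|f\|$ in place of $\|f\|_\cV$.

\subsection{Choice of the centers}
We impose $\la f_i,\xi g_0\ra=0$. This holds at $t_0$, and by \eqref{feq} it persists if
\begin{equation}\label{mod}
\la\p_\theta\mathsf Z\mu\be,\xi g_0\ra=\la\p_\theta(a+\sR_0)f-\nu\cF,\xi g_0\ra .
\end{equation}
The left side is $(-\vs^{-1/2}+O^L(\mu))\mu\be$. The right side is affine in $\mu\be$, with a coefficient that is small by \eqref{boot}. So \eqref{mod} determines $\be$ as a locally Lipschitz function of $(t,\mathfrak p)$. Together with \eqref{Duh}, the equation $\dot X=V+\be$ is a Volterra system. It is solved by contraction as long as \eqref{sep} and \eqref{boot} hold. From \eqref{eps}, \eqref{F} and \eqref{mod},
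\begin{equation}\label{ebound}
|\mu\be|\lL\|f\|+\nu^{20}\mu,\qquad\epsilon\le\mu^{1/5}.
\end{equation}

Now invert the matrix on the left of \eqref{mod} and substitute in \eqref{feq}. We get
\begin{equation}\label{feq2}
\mu^2\p_tf+\p_\theta\sN f=\nu(\vs^{-1}\sL f+\cF'),\qquad\sN=(1-\cP_0)(\gamma\sH+a+\sR),
\end{equation}
where $\cF'$ satisfies \eqref{F}. The operator $\sR$ differs from $\sR_0$ by a finite-rank term and has the same bounds and support. The operator $\sN$ depends only on $\mathfrak p$, and by construction its range is orthogonal to $\xi g_0$.

\subsection{Decoupling of the radial error}
The radial part of $f$ forces the non-radial part through $\sN\cP_0$. This term has size $\mu$, which may be far larger than $\nu$. The next lemma removes it.

\begin{Lemma}\label{graph}
There is an operator $\sT=\sT\cP_0$, depending on $\mathfrak p$, such that, as operators from $\cV^*$ to $\cV_\perp$,
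\[
\sT=O^L(\mu),\qquad\cD\sT+\p_\theta\sN(\cP_0+\sT)=O^L(\nu\mu).
\]
\end{Lemma}
\begin{proof}
On $\DD_{4L}$, polynomial weights cost only powers of $L$. Hence $\sN\cP_0=(1-\cP_0)\sR\cP_0$ is $O^L(\mu)$ from $\cV^*$ to $\cU_{k,\perp}$, and $\sN-\gamma\sH$ is $O^L(\mu)$ from $\cU_{k,\perp}$ to $\cU_{k+2,\perp}$. By Lemma \ref{inverse} and a Neumann series, $\sN$ has an inverse $\sN_\perp^{-1}=O^L(1)$ from $\cU_{k+2,\perp}$ to $\cU_{k,\perp}$, for $k\le2M+1$. Define
\[
\sT_0=-\sN_\perp^{-1}\sN\cP_0,\qquad\sT_{j+1}=-\sN_\perp^{-1}\p_\theta^{-1}\cD\sT_j,\qquad\sT=\sum_{j=0}^M\sT_j .
\]
Then $\sT_j=O^L(\mu(\nu+\mu^2)^j)$ from $\cV^*$ to $\cU_{2(M-j)+1,\perp}\subset\cV_\perp$. The sum telescopes, and $\cD\sT+\p_\theta\sN(\cP_0+\sT)=\cD\sT_M$.
\end{proof}

\subsection{Proof of Proposition \ref{stab}}
\textbf{Step 1. The energy.} Put $\tilde f=f-\sT f$ and $\hat f=(1-\cP_0)\tilde f\in\cV_\perp$. The norms of $f$ and $\tilde f$ are equivalent, both in $L^2$ and in $\cV$. We have $f=\hat f+(\cP_0+\sT)f$, $\sT\p_\theta=0$, and $\mu^2\p_t\sT=\cD\sT+\mu^2\be\cdot\p_X\sT$. So \eqref{feq2}, \eqref{ebound} and Lemma \ref{graph} give
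\[
t\p_t\tilde f+\nu^{-1}\p_\theta\sN\hat f=\vs^{-1}\sL\tilde f+\tilde\cF,\qquad
\|\tilde\cF\|_{\cV^*}\lL\mu^{1/5}\|\tilde f\|_\cV+\nu^{19}\mu .
\]
For a small fixed $\kappa>0$, let
\[
\mathcal E=\sum_i\big(\|\tilde f_i\|^2+\kappa\sgn(\gamma_i)\la\sM\tilde f_i,\tilde f_i\ra\big)\asymp\|f\|^2 .
\]
The operator $\p_\theta(\gamma\sH+a)$ is skew-symmetric, and its pairing with $\sM\hat f$ is controlled by \eqref{M1} and \eqref{M2}. Two applications of the second bound in \eqref{M2} show that the terms containing $\p_\theta\sR\hat f$ are $\lL\mu\|\hat f\|_*^2$. Using also \eqref{gap} and the boundedness of $\sM$ on $\cV$, we obtain
\[
\tfrac12t\dot{\mathcal E}+\nu^{-1}(c\kappa-C\mu L^C)\|\hat f\|_*^2+(c-C\kappa)\|\tilde f\|_\cV^2
\le C|\la f,g_0\ra|^2+C\|\tilde\cF\|_{\cV^*}\|\tilde f\|_\cV .
\]
Choose $\kappa$ small, and then $\nu$ small. It follows that $t\dot{\mathcal E}\lL\nu^{38}\mu^2$. Integration from $t_0$ gives $\|f\|\lL\nu^{19}\mu$, and \eqref{ebound} gives the bound on $\be$.

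\textbf{Step 2. The tails.} We use $\cL G=0$, $\{\bar\Psi_i,\tilde\vt G\}=0$ and $\epsilon\le\mu^{1/5}$. On $\DD_{4L}$ they give
\[
\big(\vs_it\p_t+\nu^{-1}\{\Psi_i^\star,\cdot\}-\cL_i\big)(e^{\mu^{1/6}}\tilde\vt G)
\ge\big(c\mu^{1/6}-C\mu^{1/5}L^C\big)\tilde\vt G-CL^Ce^{-9L^2/4}.
\]
The term $e^{-2L^2}$ in $\bar q_i$ increases in time and contributes $2\vs_ib_i\mu^2Le^{-2L^2}$, which dominates the last term. Thus $\bar q_i$ is a supersolution on all of $\HH$, and $q_i/\Gamma_i\le\bar q_i$.

Testing \eqref{Weq} with $\vt$ gives $|t\frac d{dt}\int\vt W_i|\lL e^{-L^2/4}$. Hence $1-\int\vt W_i\lL e^{-L^2/4}$. All three bounds in \eqref{boot} are improved, which completes the proof. \qed

\section{Proof of Theorem \ref{T1}}\label{S5}

We have $Q_i=G(1+O^L(\mu))$ and $\Phi_i(\xi)=\xi+O^L(\mu)$. In the coordinates $(r,z)$, the point $\mathsf Y_i(\xi)$ is $X_i+\delta_i(\xi+O^L(\mu))$. Since $q_i/\Gamma_i\ge0$ has mass at most $1$, \eqref{final} implies \eqref{L1} for the solutions of Section \ref{S4}.

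Now fix $\nu$ and let $t_0\to0$. The bound $|\dot X|\lL1$ is integrable at $t=0$. Along a subsequence, the final times therefore converge to some $T>0$, and the curves converge uniformly. By \eqref{slow}, \eqref{Duh} and dominated convergence, the other parameters converge too, and $b_i$ is given by \eqref{width} in the limit. The limit satisfies \eqref{slow} and
\begin{equation}\label{limit}
\dot X=V(\mathfrak p)+\be,\qquad|\be|\lL\nu^{19}\quad\text{a.e. on }(0,T).
\end{equation}
Proposition \ref{laws} then gives \eqref{Dyson} with the stated error. The alternative at time $T$ passes to the limit.

By \cite{GS15}, the vorticity and the velocity $\mathbf u$ satisfy
\[
\|\omega(t)\|_{L^1}\le\sum_i|\Gamma_i|,\qquad(t-t_0)\|\omega(t)\|_{L^\infty}+(t-t_0)^{1/2}\|\mathbf u(t)\|_{L^\infty}\le C_\nu .
\]
By parabolic regularity, a further subsequence of the vorticities converges locally uniformly for $t>0$. The velocities converge by the kernel bound. So Duhamel's formula between positive times passes to the limit. Fatou's lemma gives \eqref{L1}, which also identifies the initial trace. \qed

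\section{Estimation of the impulse and the binding energy}\label{S6}

From now on the data are \eqref{pair} and $A=2$. Put
\[
p=r_1-r_2,\qquad\beta=b_1-b_2=\frac1t\int_0^tp\,dt',\qquad\cG=\cG(X_1,X_2).
\]
By \eqref{speed}, \eqref{limit} and the antisymmetry of $\p_z\cG$, the impulse is almost conserved:
\begin{equation}\label{imp}
r_1^2+r_2^2=2+O(\nu^{11}),\qquad\text{so that}\qquad r_1+r_2=\sqrt{4-p^2}+O(\nu^{11}).
\end{equation}
Integrating \eqref{Dyson} on $[0,1/\lam]$ gives $r_i=1+O(1/\lam)$ and $\zeta=d+O(1/\lam)$ there. In particular $T>1/\lam$. Below, $t\in[1/\lam,T]$, so $L\asymp\lam$ and $\mu L^C\le\nu^c$ with $c=(1-s)/4$.

Consider the approximation of Section \ref{S3} for a single ring of unit circulation. Apart from $\mu$ and a translation, it depends on $\mathfrak q=(r,b,(Q_\alpha))$. Let $E^\circ$ be its energy, and let $Z^\circ$ be the value of $\mu^2\int r^2q^2\,dY$. By \eqref{kernel}, with $c_0=\frac32\log2+\frac12\gamma_E-2$,
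\begin{equation}\label{single}
E^\circ=\frac r{4\pi}\Big(L+\frac32\log r-\frac12\log b+c_0\Big)+O^L(\mu),\qquad Z^\circ=\frac{r^2}{8\pi b}+O^L(\mu).
\end{equation}
Let $\mathfrak q_i$ be the parameters of the $i$th ring, and let $\mathfrak q_i^1$ be obtained by replacing $r_i$ with $1$. We define the \emph{binding energy}
\[
B=E[q^a]-E^\circ(\mathfrak q_1^1)-E^\circ(\mathfrak q_2^1).
\]
Let $\Sigma=\sum_\alpha|Q_{1,\alpha}-Q_{2,\alpha}|$, measured in a seminorm strong enough for the finitely many Lipschitz bounds in the next proof. Set
\[
\cR=\nu^c\big(p^2+\beta^2+\Sigma^2+\la\zeta\ra^{-3}\big)+\nu^{10}.
\]
Note that $\cR=O(\nu^{c/2})$. Let $T'$ be the first time in $[1/\lam,T]$ at which $|B|\ge U(d)+1$, or $T'=T$ if there is none.

\begin{Lemma}\label{reduced}
One has $B(1/\lam)=U(d)+o(1)$. Uniformly on $[1/\lam,T']$,
\begin{equation}\label{apriori}
p^2\le C\lam^{-1}\log\lam,\qquad|X_1-X_2|^2\ge C^{-1}\lam^{-1}\log\lam,
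\end{equation}
and, almost everywhere,
\begin{align}
\dot\zeta&=-(1+o(1))\frac L{4\pi}p+O(|\beta|+\cR^{1/2}),\label{R1}\\
\dot p&=-(2+o(1))\p_\zeta\cG+O(\nu^c\la\zeta\ra^{-4}+\nu^{10}),\label{R2}\\
B&=\cG-(1+o(1))\frac L{16\pi}p^2+O(|p\beta|+\cR),\label{R3}\\
t\dot B&=-(1+o(1))\frac{p^2}{32\pi}+(1+o(1))\frac{p\beta}{16\pi}+O(\cR).\label{R4}
\end{align}
\end{Lemma}
\begin{proof}
\textbf{Step 1. The binding energy.} By \eqref{Green} and \eqref{sep}, each derivative of $\cG$ is $O(\lam^C\la\zeta\ra^{-3})$, and each derivative of $\p_\zeta\cG$ is $O(\lam^C\la\zeta\ra^{-4})$. By Remark \ref{inter}, $\chi_i$ differs from its single-ring value by $O^L(\mu\la\zeta\ra^{-3})$. The same is then true of the self-energy of $q_i^a$, of $\mu^2\int r^2(q_i^a)^2$, and of the self-induced speed. Hence
\[
B=\cG+\sum_i\big(E^\circ(\mathfrak q_i)-E^\circ(\mathfrak q_i^1)\big)+O(\cR).
\]
If $P(\mathfrak q)=O^L(\mu)$, write $P(\mathfrak q)-P(\mathfrak q^1)=(r-1)P_1(\mathfrak q)$. By \eqref{imp},
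\begin{equation}\label{even}
\sum_i\big(P(\mathfrak q_i)-P(\mathfrak q_i^1)\big)=(r_1+r_2-2)P_1(\mathfrak q_2)+(r_1-1)\big(P_1(\mathfrak q_1)-P_1(\mathfrak q_2)\big)=O(\cR).
\end{equation}
Therefore \eqref{single} gives
\[
B=\cG+\frac L{4\pi}\big(\sqrt{4-p^2}-2\big)+O(p^2+|p\beta|+\cR).
\]
This yields the value at $1/\lam$. Before $T'$ it also gives $C^{-1}\lam p^2-C\le\cG\le C\lam p^2+C$. At small distances $\cG\asymp\log(1/|X_1-X_2|)$, and $|p|\le|X_1-X_2|$. These facts imply \eqref{apriori}. Thus $r_i,b_i=1+o(1)$, and \eqref{R3} follows.

\textbf{Step 2. The relative motion.} The radial component of \eqref{speed} has no self-induced part, which gives \eqref{R2}. The difference of the self-induced axial speeds is $-Lp/(4\pi r_1r_2)+O(|p|+|\beta|+\cR^{1/2})$. Since $\cG$ is a function of $r_1r_2$ and $p^2+\zeta^2$, \eqref{apriori} gives
\[
|(r_1^{-1}\p_{r_1}-r_2^{-1}\p_{r_2})\cG|\le C|p|(1+|X_1-X_2|^{-2})=o(L)|p| .
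\]
This proves \eqref{R1}.

\textbf{Step 3. The energy balance.} By \eqref{energy} and \eqref{limit}, $t\frac d{dt}E[q^a]=-\sum Z^\circ(\mathfrak q_i)+O(\cR)$. By \eqref{slow} and Remark \ref{inter},
\[
t\frac d{dt}E^\circ(\mathfrak q_i^1)=Z^1(\mathfrak q_i)+O(\cR),\qquad
Z^1(\mathfrak q):=\cD_1\big[E^\circ(\mathfrak q^1)\big]=-\frac r{8\pi b}+O^L(\mu),
\]
where $\cD_1$ is the single-ring derivation. For a single ring, $V^r=O^L(\nu^{20})$. So \eqref{energy}, which holds for all admissible parameters, shows that $Z^\circ+Z^1=O(\nu^{10})$ at $r=1$. Applying \eqref{even} to the $O^L(\mu)$ part of $Z^\circ+Z^1$, we find
\[
t\dot B=-\sum_i\frac{r_i(r_i-1)}{8\pi b_i}+O(\cR).
\]
By \eqref{imp}, the two numerators have sum $(\frac14+o(1))p^2+O(\nu^{10})$ and difference $(1+o(1))p$. This gives \eqref{R4}.
\end{proof}

\section{Proof of Theorem \ref{T2}}\label{S7}

\subsection{Widening of the orbit}
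\textbf{Step 1. The fast motion.} Put $v=-p\sqrt{L/16\pi}$, $\bar v=-\beta\sqrt{L/16\pi}$ and $d\tau=\sqrt{L/\pi}\,dt$. On $[1/\lam,T']$, Lemma \ref{reduced} gives
\begin{equation}\label{fast}
\frac{d\zeta}{d\tau}=(1+o(1))v+o(1),\qquad(1+o(1))v^2=\cG-B+o(1).
\end{equation}
Fix a small $\epsilon>0$. Where $|\zeta|\ge\epsilon$, we also have $\cG=U(\zeta)+o(1)$ and $dv/d\tau=\frac12U'(\zeta)+o(1)$. There the motion converges, on bounded $\tau$-intervals, to that of the smooth equation $\zeta''=\frac12U'(\zeta)$.

Where $|\zeta|\le\epsilon$, we have $C^{-1}\log(1/\epsilon)\le v^2\le C\log(1/|\zeta|)$ for small $\nu$. So this zone is crossed monotonically, in the direction of $-p$, and the smaller ring overtakes the larger one. One crossing contributes $O(\epsilon\sqrt{\log(1/\epsilon)})$ to $\int(1+v^2)\,d\tau$. Consequently, on every unit $\tau$-interval, both $\int v^2d\tau$ and the number of passages are bounded.

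Suppose that $B\to B_*$ uniformly on intervals whose $\tau$-length tends to infinity. Letting $\nu\to0$ and then $\epsilon\to0$ gives two cases.
\begin{itemize}
\item Let $B_*=U(D)>0$. Between consecutive passages, the elapsed $\tau$-time is $\Pi(D)+o(1)$. Moreover $\max|\zeta|=D+o(1)$, $\int v^2d\tau=J(D)+o(1)$ and $\int v\,d\tau=o(1)$.
\item Let $B_*\le0$. The motion is monotone in every bounded range of $\zeta$, so the proportion of time spent in such a range tends to zero. Thus $|v|\to|B_*|^{1/2}$ in quadratic mean. If $B_*<0$, then $v$ keeps its sign.
\end{itemize}

\textbf{Step 2. The slow motion.} By \eqref{apriori} and \eqref{R4}, $B$ changes by $o(1)$ on $[1/\lam,1]$. For $t=\nu^{-u}\ge1$ we have $L=(1-u)\lam/2$, and \eqref{R4} becomes
\[
(1-u)\frac{dB}{du}=-v^2+2v\bar v+o(1+v^2+\bar v^2).
\]
Up to $o(1)$, $\bar v(t)$ is the mean of $v$ on $[t/\lam,t]$, so it is bounded. By Step 1, the functions $u\mapsto B$, stopped at $T'$, converge uniformly along subsequences to a Lipschitz function $B_*$ with $B_*(0)=U(d)$. Before the limiting stopping time, the two cases above and dominated convergence give
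\[
(1-u)B_*'=-\frac{J(D)}{\Pi(D)}\quad\text{where }B_*=U(D)>0,\qquad
(1-u)B_*'=|B_*|\quad\text{where }B_*\le0 .
\]
As a function of $B_*>0$, $J$ has derivative $-\Pi/2$. Hence $J(D(u))=J(d)/\sqrt{1-u}$ for $u<s_*$. At $s_*$ the function $B_*$ reaches zero. It stays there, since $B_*B_*'\le0$.

In particular $0\le B_*\le U(d)$, so $T'=T$. By \eqref{apriori} the inequalities \eqref{sep} are strict, so $T=\nu^{-s}$. The limit $B_*$ is unique, and the whole family converges.

Let $t=\nu^{-u}$ with $0<u<s_*$ and $u\le s$. The interval $[0,t/\lam]$ contains $O(t/\sqrt\lam)$ passages. Step 1, applied on $[t/\lam,t]$, therefore gives
\begin{equation}\label{count}
\cN(t)\sim\frac{t\sqrt{L/\pi}}{\Pi(D(u))} .
\end{equation}
Step 1 and the inequality $\cG\ge B-o(1)$ give $\max_{[0,t]}|\zeta|\to D(u)$. This proves (i).

\subsection{The end of the leapfrogging}
Let $s\ge s_*$. The lower bound for $\cN$ follows from \eqref{count}. For the upper bound, let $t_1\asymp\nu^{-s_*/2}$ be a passage, and let $t_2>t_1$ be the last zero of $p$ in $[0,\nu^{-s}]$. The signs of $p$ at consecutive passages are opposite, so at most one passage follows $t_2$. For $1/\lam\le\kappa\le1$, put
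\[
\av g=\int_{t_1}^{t_2}g\,t^{\kappa-1}dt,\qquad\cI=t_1^\kappa+\av{p^2+\cG/\lam}.
\]
All estimates below hold on $[t_1,t_2]$ and are uniform in $\kappa$. We use Hardy's inequality in the form $\av{(t^{-1}\int_{t_1}^tg)^2}\le4\av{g^2}$.

\textbf{Step 1. The memory terms.} The inequalities of Hardy and Cauchy--Schwarz give $\av{\beta^2}+t^\kappa\beta^2\le C\cI$. Subtract the equations \eqref{slow} for the two rings. Remark \ref{inter} and induction on $|\alpha|$ give, in every seminorm,
\[
\Sigma(t)\le\lam^C\Big(\Big(\frac{t_1}t\Big)^{1/2}+\int_{t_1}^t\Big(\frac{t'}t\Big)^{1/2}\big(|p|+|\beta|+\la\zeta\ra^{-3}\big)\frac{dt'}{t'}\Big).
\]
Since $\la\zeta\ra^{-3}\le C\cG$, it follows that
\begin{equation}\label{mem}
t^\kappa(\beta^2+\Sigma^2)\le\lam^C\cI,\qquad\av\cR=o(\cI).
\end{equation}

Put $g=|\beta|+\cR^{1/2}+\lam t^{-3/5}$, so that $\av{g^2}\le C\cI$. Let $(t',t'')$ be a maximal subinterval of $(t_1,t_2)$ on which $\hat\zeta=|\zeta|-t^{2/5}$ is positive. There \eqref{R2} gives $p(t)=p(t'')+O(t^{-3/5})$. By \eqref{R1},
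\[
\frac{d\hat\zeta}{dt}=-(1+o(1))\frac L{4\pi}p(t'')\sgn\zeta+O(g).
\]
We have $\hat\zeta(t')=0$, and either $\hat\zeta(t'')=0$ or $p(t'')=0$. In both cases $\lam|p(t'')|(t''-t')\le C\int_{t'}^{t''}g$. Since $(t-t')/(t''-t')\le t/t''$,
\[
\frac{\hat\zeta(t)}t\le\frac Ct\int_{t_1}^tg+\frac C{t''}\int_{t_1}^{t''}g\le Ct^{-\kappa/2}\av{g^2}^{1/2}.
\]
Hence $\av{\zeta^2/t^2}\le C\lam\av{g^2}$.

By \eqref{R1}, $p=-4\pi\dot\zeta/L+o(|p|)+O(g/\lam)$. Insert this in $t\beta=t_1\beta(t_1)+\int_{t_1}^tp$, integrate by parts, and apply Hardy's inequality. This gives
\[
\av{\beta^2}\le o(\cI)+C\lam^{-2}\av{\zeta^2/t^2+g^2}=o(\cI).
\]
So in fact $\av{g^2}=o(\cI)$, and
\begin{equation}\label{small}
\av{\beta^2+\cR+\lam^{-1}\zeta^2/t^2}=o(\cI).
\end{equation}

\textbf{Step 2. A virial identity.} By \eqref{Green} there is $\zeta_0$ such that $|\zeta\p_\zeta\cG|\ge2.9\,\cG$ for $|\zeta|\ge\zeta_0$. Let $\mathbf 1$ be the indicator of this range. For $R\ge\zeta_0$, let $\phi$ be the odd function with $\phi'(\zeta)=\min\{1,(|\zeta|/R)^{1/4}\}$. Then $\frac45|\zeta|\phi'\le|\phi|\le|\zeta|\phi'$. The function $p\,\phi(\zeta)$ vanishes at $t_1$ and $t_2$, so
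\[
\av{p\phi'\dot\zeta+\phi\dot p+(\kappa-1)p\phi/t}=0 .
\]
By \eqref{R1}, \eqref{R2} and the crude bound $|\zeta|\le\nu^{-2}$, the three terms satisfy
\begin{gather*}
p\phi'\dot\zeta=-(4+o(1))v^2\phi'+O(|p|g),\qquad
\phi\dot p\ge4.6\,\cG\phi'\mathbf 1-C\cR-C\nu^8,\\
|p\phi|/t\le0.01\,v^2\phi'+C\lam^{-1}\zeta^2/t^2 .
\end{gather*}
With \eqref{small} we conclude that, uniformly in $R$,
\begin{equation}\label{vir}
\av{v^2\phi'}\ge1.12\,\av{\cG\phi'\mathbf 1}-o(\cI).
\end{equation}

\textbf{Step 3. Decay of the binding energy.} Suppose that $B\le\epsilon$ on $[t_3,t_2]$, where $t_3\ge t_1$ and $0<\epsilon\le\epsilon_0$ for a small constant $\epsilon_0$. Where $|\zeta|\le\zeta_0$, \eqref{fast} gives $\cG\le2v^2$ for $t\ge t_3$, and $\cG\le2v^2+C$ for $t\le t_3$. Together with \eqref{vir} for $R=\zeta_0$, this yields
\begin{equation}\label{coer}
\cI\le C\av{p^2}+Ct_3^\kappa .
\end{equation}

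Next take $R=c_1\epsilon^{-1/3}$, with $c_1$ small. For $t\ge t_3$ we then have $B(1-\phi')\le0.1\,\cG\phi'\mathbf 1+C\epsilon\cG$. By \eqref{R3}, \eqref{small} and \eqref{vir},
\[
\av{B\phi'}\le CR^{-1/4}\av\cG-0.1\,\av{\cG\phi'\mathbf 1}+o(\cI).
\]
Adding the two bounds, and using $|B|\le C$ before $t_3$, gives
\[
\kappa\av B\le C\kappa\lam\epsilon^{1/12}\cI+Ct_3^\kappa+o(\cI).
\]
Now multiply \eqref{R4} by $t^{\kappa-1}$ and integrate:
\[
\frac{\av{p^2}}{32\pi}=t_1^\kappa B(t_1)-t_2^\kappa B(t_2)+\kappa\av B+o(\cI).
\]
Since $p(t_2)=0$, \eqref{R3} and \eqref{mem} give $t_2^\kappa B(t_2)\ge-o(\cI)$. Choose $\kappa\lam=\min\{\lam,c_2\epsilon^{-1/12}\}$, with $c_2$ small. Then \eqref{coer} implies the first of the bounds
\begin{equation}\label{decay}
\cI\le Ct_3^\kappa,\qquad B(t)\le C\kappa\lam\,(t_3/t)^\kappa\quad(t_1\le t\le t_2).
\end{equation}
The second follows by integrating $\frac d{dt}(t^\kappa B)$ from $t_1$ to $t$, using \eqref{R3} and \eqref{R4}.

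\textbf{Step 4. Iteration.} Suppose that $\kappa<1$, and put $K=\kappa\lam=c_2\epsilon^{-1/12}$. If $\epsilon_0$ is small, \eqref{decay} gives
\[
B\le CKe^{-\sqrt K}\le\epsilon/2\qquad\text{for }t_3\nu^{-1/\sqrt K}\le t\le t_2 .
\]
Since $B_*=0$ on $[s_*,s]$, we may start from $t_3=\nu^{-s_*}$ and any fixed $\epsilon=\epsilon_1\le\epsilon_0$. We halve $\epsilon$ until $\kappa=1$. The increments $K^{-1/2}$ form a geometric series, so at the end $t_3\le\nu^{-s_*-C\epsilon_1^{1/24}}$.

For $\kappa=1$, \eqref{decay} gives $\int_{t_1}^{t_2}p^2dt\le Ct_3$. By \eqref{fast}, each passage contributes at least $C^{-1}\lam^{-3/2}$ to this integral. Since $\epsilon_1$ is arbitrarily small, $\cN(\nu^{-s})\le\nu^{-s_*-o(1)}$.

Finally, fix $R>0$. For $t\ge\nu^{-s_*}$ we have $B=o(1)$. Each complete visit to $\{|\zeta|\le R\}$ then contains one passage and lasts a time at most $C_R$. Conversely, since $|\dot\zeta|\le C\lam$, each passage accounts for a time at least $(C_R\lam)^{-1}$ in this set. This proves the second assertion of (ii). \qed

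\appendix
\section{Auxiliary proofs}\label{App}

We work on one angular mode $e^{im\theta}$, $m\ne0$. Let $\p=\rho\p_\rho+1$ be the skew-adjoint generator of the dilations $U_\tau=e^{\tau\p}$, and put $\varpi=\rho/(1+\rho^2)$. For an operator $\sB$ we write $\sB'=[\p,\sB]$.

\subsection{A virial inequality at the Lamb--Oseen vortex}

\begin{Lemma}\label{virial}
Uniformly in $m\ne0$, one has $|\la\sH^{(j)}f,g\ra|\le C\|\varpi f\|\|\varpi g\|$ for $j=1,2,3$, and
\[
-\la\sH'f,f\ra\ge c\|\varpi f\|^2-C|\la f,\xi g_0\ra|^2 .
\]
\end{Lemma}
\begin{proof}
The operator $\rho^{-1}\cK\rho^{-1}$ commutes with dilations and has norm at most $m^{-2}$. For $j\ge1$ we have $|(\rho\p_\rho)^j\sigma|\le C\varpi^2$, and for $j\ge0$ we have $|(\rho\p_\rho)^j(\rho g_0)|\le C\varpi$. This proves the upper bounds.

Put $\eta=g_0f$ and $P(x)=e^x-1-x$. Since $\rho\p_\rho\sigma=-2(\sigma-e^{-x})$ and $\rho\p_\rho(\rho g_0)=(1-x)\rho g_0$,
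\[
-\tfrac12\la\sH'f,f\ra=I_0-I_1,\qquad I_0=\int\frac Px|\eta|^2,\qquad I_1=\operatorname{Re}\la(x-1)\eta,\cK\eta\ra .
\]
Here $I_0\asymp\|\varpi f\|^2$. Up to a constant factor the measure is $dx$, and $-\Delta=-\p_xx\p_x+m^2/(4x)$. By density we may take $\eta$ smooth and compactly supported in $0<x<\infty$.

\emph{The case $|m|\ge2$.} For $m=2$, the positive function $\psi=x/(4+x)^2$ solves $-\Delta\psi=24(4+x)^{-2}\psi$. Hence $0\le\cK\le(4+x)^2/24$ on all modes $|m|\ge2$. Completing the square gives
\[
I_1\le\tfrac14\la x\eta,\cK(x\eta)\ra\le\frac1{96}\int x^2(4+x)^2|\eta|^2 .
\]
By the Taylor series of $P$ and the bound $x^3/5\le x^2/2+x^4/50$,
\[
96P-x^3(4+x)^2\ge x^2\Big(48-4x^2-\frac{x^3}5+\frac{2x^4}{15}\Big)\ge x^2\Big(48-\frac92x^2+\frac{17}{150}x^4\Big)>0 .
\]
The ratio $x^3(4+x)^2/(96P)$ tends to zero at $0$ and at $\infty$, so its maximum is less than $1$. Thus $I_1\le(1-c)I_0$.

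\emph{The case $|m|=1$.} Write $\cK\eta=x^{-1/2}u(x)e^{im\theta}$ and $w=u_x$. The radial factor of $\eta$ is then $-\sqrt x\,w_x$. Moreover $u(0)=0$, $w$ vanishes for large $x$, and $|u(\infty)|$ is a constant multiple of $|\la f,\xi g_0\ra|$. Integration by parts gives
\[
I_0=\int_0^\infty P|w_x|^2dx,\qquad I_1=\int_0^\infty(x-1)|w|^2dx+\tfrac12|u(\infty)|^2 .
\]
We have $\int_1^\infty(x-1)|w|^2=-\operatorname{Re}\int_1^\infty(x-1)^2\bar ww_x$. By Cauchy--Schwarz, this is at most $\int_1^\infty(x-1)^3|w_x|^2$. For $a\ge0$,
\[
P(1+a)\ge e\Big(\frac{a^2}2+\frac{a^3}6+\frac{a^4}{24}\Big)\ge e\Big(\frac16+\frac1{\sqrt{12}}\Big)a^3\ge\frac65a^3 .
\]
Therefore $I_1\le\frac56I_0+\frac12|u(\infty)|^2$.
\end{proof}

\subsection{Proof of Proposition \ref{Mourre}}
\textbf{Step 1. Definitions.} Let $\ell=\ell_0/|m|$, where $\ell_0\le\frac12$ is a small constant. On the mode $m$, put
\[
\mathsf J=\mathrm{p.v.}\!\int_\R\frac{e^{-|\tau|/\ell}}{2\tau}U_\tau\,d\tau,\qquad\sM=i\sgn(m)\mathsf J,\qquad
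f^\flat=(1+\ell\p)^{-1}f,\qquad\|f\|_*=\|\varpi f^\flat\| .
\]
For general $f$ we sum the squares over $m\ne0$. In the variable $\log\rho$, $\mathsf J$ is the Fourier multiplier $i\arctan(\ell\,\cdot)$. So $\sM$ is bounded, self-adjoint and real.

The logarithms of the weights $\rho^{\pm1}$ and $\varpi$ are $1$-Lipschitz in $\log\rho$. Conjugation by these weights changes the kernel of $\mathsf J$ by at most $Ce^{-|\tau|}$. Since $\mathsf J$ commutes with $\p$, it follows that $\sM$ is bounded on $\cV$ and for $\|\cdot\|_*$. The second bound in \eqref{M2} follows from $\la f,\varphi\ra=\la f^\flat,(1-\ell\p)\varphi\ra$ and $|m|\,\|\varpi^{-1}(1-\ell\p)\varphi\|\le C\|\la\xi\ra^2\nabla\varphi\|$.

\textbf{Step 2. A commutator formula.} Let $\sB$ be bounded and self-adjoint, with $|\la\sB^{(j)}f,g\ra|\le K\|\varpi f\|\|\varpi g\|$ for $j=1,2,3$. Put $\sB_\tau=\int_0^1U_{u\tau}\sB'U_{-u\tau}\,du$. Then $[\mathsf J,\sB]=\frac12\int e^{-|\tau|/\ell}\sB_\tau U_\tau\,d\tau$. Substituting $f=(1+\ell\p)f^\flat$ gives
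\[
\la[\mathsf J,\sB]f,f\ra=\frac12\int e^{-|\tau|/\ell}\big\la\big(\sB_\tau(1-\ell^2\p_\tau^2)-\ell\sB_\tau'(1+\ell\p_\tau)\big)U_\tau f^\flat,f^\flat\big\ra\,d\tau .
\]
Integrate by parts in $\tau$, using $(1-\ell^2\p_\tau^2)e^{-|\tau|/\ell}=2\ell\delta_0$. The Dirac mass contributes $\ell\la\sB'f^\flat,f^\flat\ra$. Since $\|\varpi U_\tau g\|\le e^{|\tau|}\|\varpi g\|$, all other terms are $O(K\ell^2\|f\|_*^2)$. Hence
\begin{equation}\label{comm}
2\operatorname{Re}\la\p_\theta\sB f,\sM f\ra=-|m|\la[\mathsf J,\sB]f,f\ra=-\ell_0\la\sB'f^\flat,f^\flat\ra+O(K\ell_0^2)\|f\|_*^2 .
\end{equation}

\textbf{Step 3. Conclusion.} A smooth radial $a$ supported in $\DD_R$ satisfies $|(\rho\p_\rho)^ja|\le CR^C\|a\|_{C^4}\varpi^2$ for $j=1,2,3$. So \eqref{comm} gives the first bound in \eqref{M2}.

If $\la f,\xi g_0\ra=0$, then $|\la f^\flat,\xi g_0\ra|=\ell|\la f^\flat,\p(\xi g_0)\ra|\le C\ell_0\|f\|_*$. Take $\sB=\sH$ in \eqref{comm} and apply Lemma \ref{virial} to $f^\flat$. The result is at least $(c\ell_0-C\ell_0^2)\|f\|_*^2$. This proves \eqref{M1} for small $\ell_0$. \qed

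\end{document}
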